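\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,a4wide,amsmath,amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\sd}{\operatorname{sd}}

\title{Banach spaces with projection constant close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There is an absolute constant $\eps_0>0$ such that every real or complex
Banach space $X$, of any dimension, with absolute projection constant
$\lambda<1+\eps_0$ is isomorphic to a $1$-injective space $C(K)$, and
\[
 \lambda\le d(X,C(K))\le\lambda+40(\lambda-1)^{4/3}.
\]
The case $\lambda=1$ gives the theorems of Lindenstrauss and of Kania and
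Lewicki that $(1^+)$-injective spaces are $1$-injective. The result extends
Zippin's stability theorem to infinite dimensions and identifies its optimal
first-order constant. As a consequence, every $\mathcal L_{1,\lambda}$-space
with $\lambda<1+\eps_0$ is isomorphic to an $L_1$-space.
\end{abstract}
\maketitle

\section{Introduction}

Banach spaces are non-zero and may be real or complex. A space $X$ is
\emph{$\lambda$-injective} if it is the range of a projection of norm at most
$\lambda$ on every Banach space containing it isometrically. The infimum of
these $\lambda$ is the absolute projection constant $\lambda(X)$. Thus $X$ is
\emph{$(1^+)$-injective} exactly when $\lambda(X)=1$. We write $d$ for the
Banach--Mazur distance.

By the theorem of Goodner, Nachbin, Kelley and Hasumi (see \cite{DDLS}), the
$1$-injective spaces are, up to isometry, the spaces $C(K)$ with $K$
\emph{Stonean}, that is, compact, Hausdorff and extremally disconnected. The
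classical $P_\lambda$ problem asks whether every $\lambda$-injective space is
isomorphic to one of these.

\subsection*{Previous results}
Near $\lambda=1$ the best results known to us are the following.
\begin{enumerate}
\item \emph{Arbitrary dimension, $\lambda(X)=1$.} Then $X$ is $1$-injective.
This is due to Lindenstrauss \cite[Theorem 6.10]{Lin} for real scalars and to
Kania and Lewicki \cite{KL} for complex scalars.
\item \emph{Finite dimension, real scalars.} Zippin \cite{Zip} proved that
$d(X,\ell_\infty^{\dim X})\to1$ as $\lambda(X)\to1$, uniformly in the
dimension. The best estimate is that of Der\k{e}gowska and Lewandowska
\cite{DL}: if $\lambda(X)=1+\eps<22/21$, then
\[
 d(X,\ell_\infty^{\dim X})\le\frac{1+\eps}{1-21\eps}=1+22\eps+O(\eps^2).
\]
In \cite{DL2} they conjecture the bound $(1+\eps)/(1-3\eps)$ for $\eps<1/3$,
and prove it for subspaces of $\ell_\infty^N$ of codimension at most two.
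\item \emph{Dimension $n$, either field.} Kobos \cite{Kob} proved
$d(X,\ell_\infty^n)<1+14(n\eps)^{1/3}$ for $0<\eps\le(2560n)^{-1}$. He needs
projections of norm at most $1+\eps$ only from $(n+1)$-dimensional
superspaces.
\end{enumerate}

\subsection*{New results}
Throughout, $\eps_0=10^{-162}$.

\begin{maintheorem}\label{A}
Let $X$ be a real or complex Banach space with $\lambda(X)<1+\eps_0$. There is
a Stonean space $K$, unique up to homeomorphism, such that
\begin{equation}\label{main}
 \lambda(X)\le d(X,C(K))\le\lambda(X)+40\,(\lambda(X)-1)^{4/3}.
\end{equation}
If $\lambda(X)=1$, then $X$ is isometric to $C(K)$.
\end{maintheorem}

Theorem~\ref{A} solves the $P_\lambda$ problem on an interval of values of
$\lambda$, with no restriction on the dimension. It contains both theorems in
(1), and its proof uses neither. It also shows that
$d(X,C(K))=1+\eps+o(\eps)$ when $\lambda(X)=1+\eps$, uniformly in $X$. So,
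even for finite-dimensional real spaces, it replaces the known first-order
coefficient $22$, and the conjectured coefficient $4$, by the optimal
coefficient $1$. Our range of $\eps$ is much smaller than that of \cite{DL}.
We have not optimised $\eps_0$, and we do not claim that the exponent $4/3$ is
best possible.

\begin{maintheorem}\label{B}
If $\lambda(Y^*)<1+\eps_0$, then there is a measure $m$ with
\[
 d(Y,L_1(m))\le1+3(\lambda(Y^*)-1).
\]
In particular, every $\mathcal L_{1,\lambda}$-space with $\lambda<1+\eps_0$
is isomorphic to an $L_1$-space. So is the range of every projection of norm
less than $1+\eps_0$ on an $L_1$-space.
\end{maintheorem}

This settles the case $p=1$ of the question, studied by Alspach \cite{Als},
whether $\mathcal L_{p,\lambda}$-subspaces of $L_p$ with $\lambda$ close to
$1$ are isomorphic to $L_p$-spaces.

\subsection*{Method and credits}
The proof in \cite{KL} rests on finding an extreme point of the unit ball.
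The examples in that paper show that there need be none once $\lambda(X)>1$.
We work instead with the product $P(|x|^2y)$ induced by a projection $P$ onto
$X$. Such products go back to Choi and Effros \cite{CE}; Kitaev \cite{Kit}
proved a stability theorem for approximate versions in finite dimensions.

The main step (Section~\ref{s:char}) produces functionals that are almost
multiplicative for this product, \emph{simultaneously for all $x$ and $y$}.
The difficulty is to stop errors from accumulating as more vectors are
treated. We replace the level sets of $|x|$ by solutions of a minimal cut
problem. These have a one-sided minimality property that passes to
intersections with no loss. This idea is borrowed from the theory of
outward-minimising sets (see \cite{HI}), and the cut problem is the one used
in total variation denoising \cite{Cha}. Improving an almost invariant set by
applying an operator was suggested by Kun's work \cite{Kun}.

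In Section~\ref{s:K} a minimal norming set of these functionals yields $K$,
in the spirit of Cohen's construction of injective envelopes \cite{Coh}.
Section~\ref{s:sharp} improves a good isomorphism to an asymptotically optimal
one. Like \cite{Zip,DL}, it rounds vectors to disjointly supported ones and
projects. The additional point is that the first-order errors cancel.

\section{Preliminaries}

Measures on compact spaces are Radon measures, $\delta_k$ is the unit mass at
$k$, and $B_X$ is the closed unit ball of $X$. We identify
$\ell_\infty(\Gamma)$ with $C(\Omega)$, where $\Omega$ is the Stone--\v Cech
compactification of $\Gamma$; this $\Omega$ is Stonean. We use the following
standard facts; see \cite{DDLS}.
\begin{enumerate}
\item[(F1)] An operator $T$ into a $\lambda$-injective space extends to any
superspace of its domain with norm at most $\lambda\|T\|$. If $K$ is Stonean,
then $C(K)$ is $1$-injective, and therefore $\lambda(X)\le d(X,C(K))$.
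\item[(F2)] A bounded continuous scalar function on a dense open subset of a
Stonean space extends continuously to the whole space.
\item[(F3)] (Gleason \cite{Gle}.) For every compact Hausdorff space $L$ there
are a Stonean space $K$ and a continuous surjection $\rho\colon K\to L$ that
maps no proper closed subset of $K$ onto $L$.
\item[(F4)] Let $K$ be Stonean. Let $N(K)$ consist of the measures $m$ with
$|m|(F)=0$ for all closed nowhere dense $F$. Then $N(K)$ is a band in
$C(K)^*$, and so is isometric to an $L_1$-space. If $N(K)$ separates the
elements of $C(K)$, then $N(K)^*=C(K)$ canonically (Dixmier \cite{Dix}).
\end{enumerate}

\begin{lemma}\label{majorant}
Let $T\colon C(K_1)\to C(K_2)$ be an operator, with $K_2$ Stonean. There is a
positive operator $\widehat T\colon C(K_1)\to C(K_2)$ with
$\|\widehat T\|\le\|T\|$ and $|T^*\delta_k|\le\widehat T^*\delta_k$ for all
$k\in K_2$. In particular, $|Tf|\le\widehat T|f|$.
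\end{lemma}

\begin{proof}
Define $\widetilde T\colon C(K_1)\to\ell_\infty(K_2)$ by
$\widetilde Tg(k)=\int g\,d|T^*\delta_k|$. Let $\Pi$ be a norm-one projection
of $\ell_\infty(K_2)$ onto $C(K_2)$. It fixes $1$, so it is positive. Put
$\widehat T=\Pi\widetilde T$. If $|f|\le g$ and $\theta$ is a unimodular
scalar, then $\Ree(\theta Tf)\le\widetilde Tg$. Applying $\Pi$ gives
$|Tf|\le\widehat Tg$. Evaluate at $k$ and take the supremum over $f$.
\end{proof}

\section{Approximate characters}\label{s:char}

Put $\beta=10^{-18}$ and $\kappa=1+\beta^8$, so that $\eps_0=\beta^9$. In this
section $\Omega$ is Stonean and $P$ is a projection of $C(\Omega)$ onto $X$
with $\|P\|\le1+\beta^9$. For $x,y\in B_X$ define
\[
 x*y=P(|x|^2y)/\|P\|\in B_X .
\]

\begin{proposition}\label{char}
For every unit vector $x_0\in X$ there is $\chi\in B_{X^*}$ such that
$|\chi(x_0)|\ge1-53\sqrt\beta$ and
\[
 \bigl|\chi(x*y)-|\chi(x)|^2\chi(y)\bigr|\le53\sqrt\beta
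 \qquad(x,y\in B_X).
\]
\end{proposition}

We fix $x_0$ for the rest of the section.

\subsection{An almost invariant measure}
Let $Q=\widehat P$ and choose $s_0\in\Omega$ with $|x_0(s_0)|=1$. Put
\[
 \mu_0=\sum_{j\ge0}\kappa^{-j}(Q^*)^j\delta_{s_0},
 \qquad \mu=\mu_0/\|\mu_0\|.
\]
We have $\|\mu_0\|\le\kappa/(\beta^8-\beta^9)$. Since $Q^j|x_0|\ge|x_0|$, we
also have $\int|x_0|\,d\mu_0\ge\kappa/\beta^8$. Hence the probability measure
$\mu$ satisfies
\begin{equation}\label{mu}
 Q^*\mu\le\kappa\mu,\qquad\int|x_0|\,d\mu\ge1-\beta.
\end{equation}

For $F\in C(\Omega^2)$ the function $s\mapsto Q(F(s,\cdot))(s)$ is continuous.
Integrating it against $\mu$ defines a positive measure $\pi$ on $\Omega^2$.
The marginals of $\pi$ are $(Q1)\mu$ and $Q^*\mu$, and \emph{both are at most
$\kappa\mu$}. By density of continuous functions,
\begin{equation}\label{pi}
 \int h(s)F(s,t)\,d\pi=\int h(s)\,Q(F(s,\cdot))(s)\,d\mu(s)
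 \qquad(h\in L_1(\mu),\ F\in C(\Omega^2)).
\end{equation}

For continuous $f$ we have $|Pf|^2\le(Q|f|)^2\le\kappa Q(|f|^2)$. By
\eqref{mu}, $P$ therefore induces a bounded projection on $L_2(\mu)$, still
denoted by $P$. Let $H$ be its range. From \eqref{pi} and density we get
\begin{equation}\label{dom}
 \int g|Pf|\,d\mu\le\int g(s)|f(t)|\,d\pi,\qquad
 \int w|Pf|^2\,d\mu\le\kappa\int w(s)|f(t)|^2\,d\pi
\end{equation}
for $f\in L_2(\mu)$, $0\le g\in L_2(\mu)$ and $0\le w\in L_\infty(\mu)$.
Write
\[
 \mathcal D=\{|\psi|^2:\psi\in H,\ \|\psi\|_2=1\},\qquad
 \nabla f(s,t)=|f(s)-f(t)|,\qquad V(f)=\int\nabla f\,d\pi .
\]

\begin{lemma}\label{grad}
If $h\in\mathcal D$ and $x\in B_X$, then
\[
 V(h)\le4\beta^4,\qquad\int h(s)\,\nabla|x|\,d\pi\le4\beta^2 .
\]
\end{lemma}

\begin{proof}
Let $h=|\psi|^2$ with $\psi\in H$. By \eqref{dom},
$\int|\psi(s)||\psi(t)|\,d\pi\ge1$. Hence
$\int(\nabla|\psi|)^2d\pi\le2\kappa-2=2\beta^8$. Also
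$\int(|\psi(s)|+|\psi(t)|)^2d\pi\le4\kappa\le8$. The Cauchy--Schwarz
inequality gives the first estimate.

Put $a=\int h|x|^2d\mu\le1$. The marginal bounds give
\[
 \int h(s)|x(s)|^2d\pi\le\kappa a,\qquad
 \int h(s)|x(t)|^2d\pi\le\kappa a+V(h).
\]
Since $Q|x|\ge|x|$, \eqref{pi} gives $\int h(s)|x(s)||x(t)|\,d\pi\ge a$. Thus
\[
 \int h(s)(\nabla|x|)^2d\pi\le2\beta^8+4\beta^4\le6\beta^4 .
\]
As $\int h(s)\,d\pi\le2$, Cauchy--Schwarz gives the second estimate.
\end{proof}

\subsection{Firm sets}
All sets in this section are Borel subsets of $\Omega$, and $V(C)$ means
$V(1_C)$. We have $V(C^c)=V(C)$ and
$|V(C)-V(E)|\le2\kappa\mu(C\triangle E)$. Integrating the corresponding
pointwise relations gives submodularity and the coarea formula:
\[
 V(C\cup E)+V(C\cap E)\le V(C)+V(E),\qquad
 V(w)=\int_0^\infty V(\{w>r\})\,dr\quad(w\ge0).
\]
Call $C$ \emph{firm} if
\[
 V(C)\le V(C\cup E)+\beta\mu(E\setminus C)\qquad\text{for every }E.
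\]
Call $C$ \emph{heavy} if it is firm and $\int_Ch\,d\mu\ge1/3$ for some
$h\in\mathcal D$.

\begin{lemma}\label{firm}
\textup{(i)} The intersection of two firm sets is firm.

\textup{(ii)} If $C$ is heavy, there is $h'\in\mathcal D$ with
$\int_{C^c}h'\,d\mu\le8\beta$.
\end{lemma}

\begin{proof}
(i) The set function $G=V+\beta\mu$ is submodular, and $C$ is firm exactly
when $G(C)\le G(E)$ for all $E\supseteq C$. If $C$ is firm, then for every $E$,
\[
 G(C\cap E)\le G(E)+G(C)-G(C\cup E)\le G(E).
\]
So if $C_1,C_2$ are firm and $E\supseteq C_1\cap C_2$, then
\[
 G(C_1\cap C_2)=G(C_1\cap C_2\cap E)\le G(C_2\cap E)\le G(E).
\]

(ii) Let $h=|\psi|^2$, with $\psi\in H$, witness that $C$ is heavy. For every
$E$,
\[
 \nabla1_{C\cup E}+1_{E\times E}\nabla1_C\le\nabla1_C+\nabla1_E .
\]
To see this, consider whether two, one or none of $s,t$ lie in $E$.
Integrating and using firmness, we get
\[
 \int_{E\times E}\nabla1_C\,d\pi\le V(E)+\beta\mu(E).
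\]
Take $E=\{h>r\}$ and integrate over $r>0$. This gives
$\int\min\{h(s),h(t)\}\nabla1_C\,d\pi\le V(h)+\beta$. Since
$h(t)\le\min\{h(s),h(t)\}+\nabla h$, Lemma~\ref{grad} yields
\[
 \int h(t)\nabla1_C\,d\pi\le\beta+8\beta^4.
\]
Put $\psi'=P(1_C\psi)\in H$. As $P\psi=\psi$,
\[
 \psi'-1_C\psi=1_{C^c}P(1_C\psi)-1_CP(1_{C^c}\psi).
\]
By \eqref{dom},
$\|\psi'-1_C\psi\|_2^2\le\kappa\int h(t)\nabla1_C\,d\pi\le2\beta$. Hence
$\int_{C^c}|\psi'|^2d\mu\le2\beta$ and
$\|\psi'\|_2\ge3^{-1/2}-\sqrt{2\beta}\ge1/2$. Take
$h'=|\psi'|^2/\|\psi'\|_2^2$.
\end{proof}

The next lemma supplies a firm substitute for the level set $\{|x|>c\}$.

\begin{lemma}\label{cut}
For $x\in B_X$ and $c\in[0,1]$ there is a set $A=A(x,c)$ such that $A$ and
$A^c$ are firm and, for every $h\in\mathcal D$,
\[
 \int_A(c-|x|)_+^2\,h\,d\mu\le8\beta,\qquad
 \int_{A^c}(|x|-c)_+^2\,h\,d\mu\le8\beta .
\]
\end{lemma}

\begin{proof}
Put $g=|x|-c$, so $|g|\le1$, and let $F(E)=V(E)-\beta\int_Eg\,d\mu$. Then $F$
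is submodular, bounded below, and continuous for the pseudometric
$\mu(E\triangle E')$. Let $m=\inf F$. Submodularity gives
\[
 F(E\cup E')-m\le(F(E)-m)+(F(E')-m).
\]
Choose $E_j$ with $F(E_j)-m\le2^{-j}$. Then
$F(\bigcup_{j\ge l}E_j)-m\le2^{1-l}$, so
$A=\bigcap_l\bigcup_{j\ge l}E_j$ minimises $F$.

For every $E$, the inequality $F(A)\le F(A\cup E)$ gives
\[
 \beta\int_{E\setminus A}g\,d\mu\le V(A\cup E)-V(A)\le V(E).
\]
The first inequality and $g\ge-1$ show that $A$ is firm. Now take
$E=\{hg_+>r\}$ and integrate over $r>0$. By Lemma~\ref{grad},
\[
 \beta\int_{A^c}g_+^2h\,d\mu\le V(hg_+)
 \le\int h(s)\nabla|x|\,d\pi+V(h)\le8\beta^2 .
\]
The set $A^c$ minimises the functional obtained from $F$ by replacing $g$
with $-g$. The same argument therefore gives the other two assertions.
\end{proof}

\subsection{Proof of Proposition~\ref{char}}
\emph{Step 1: a heavy set.}
Put $c_0=1-10\sqrt\beta$, $A_0=A(x_0,c_0)$ and
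$h_0=|x_0|^2/\|x_0\|_2^2\in\mathcal D$. By \eqref{mu}, $h_0\le2$. Integrate
the inequality $1-c_0\le(|x_0|-c_0)_++(1-|x_0|)$ over $A_0^c$ against
$h_0\mu$. Lemma~\ref{cut}, Cauchy--Schwarz and \eqref{mu} give
\[
 10\sqrt\beta\int_{A_0^c}h_0\,d\mu\le\sqrt{8\beta}+2\beta\le5\sqrt\beta .
\]
Thus $A_0$ is heavy.

\smallskip
\emph{Step 2: one measure for all vectors.}
We claim that some probability measure $\nu$ on $\Omega$ satisfies, for all
$x,y\in B_X$ and $c\in[0,1]$,
\begin{gather}
 \min\Bigl\{\int(c-|x|)_+^2d\nu,\ \int(|x|-c)_+^2d\nu\Bigr\}\le16\beta,
 \label{n1}\\
 \int(c_0-|x_0|)_+^2d\nu\le16\beta,\label{n2}\\
 \int\bigl|P(|x|^2y)-|x|^2y\bigr|\,d\nu\le8\beta^2.\label{n3}
\end{gather}
Each condition is weak$^*$ closed in $\nu$. By compactness, it suffices to
satisfy \eqref{n2}, \eqref{n3}, and \eqref{n1} for finitely many pairs
$(x_j,c_j)$.

If $C$ is heavy and $A=A(x,c)$, then $C\cap A$ and $C\cap A^c$ are firm by
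Lemma~\ref{firm}(i). One of them is heavy, because Lemma~\ref{firm}(ii) gives
$h'\in\mathcal D$ with $\int_Ch'\,d\mu\ge2/3$. Starting from $A_0$, we thus
obtain a heavy set $C\subseteq A_0$ which, for each $j$, lies in $A(x_j,c_j)$
or in its complement.

Apply Lemma~\ref{firm}(ii) to this $C$ and put $\nu=h'\mu$. Then
$\nu(C^c)\le8\beta$, so Lemma~\ref{cut} gives \eqref{n2} and the required
instances of \eqref{n1}. Finally, $Py=y$ implies
\[
 \bigl|P(|x|^2y)(s)-|x(s)|^2y(s)\bigr|
 =\bigl|P\bigl((|x|^2-|x(s)|^2)y\bigr)(s)\bigr|
 \le2Q\bigl(\nabla|x|(s,\cdot)\bigr)(s).
\]
So \eqref{n3} follows from \eqref{pi} and Lemma~\ref{grad}. This proves the
claim.

\smallskip
\emph{Step 3: the functional.}
Define $\chi(x)=\int x\,\overline{x_0}\,d\nu$, so $\|\chi\|\le1$. By
\eqref{n2}, $\int(1-|x_0|)\,d\nu\le14\sqrt\beta$. Hence
\[
 1-\chi(x_0)=\int(1-|x_0|^2)\,d\nu\le28\sqrt\beta .
\]
Let $\sd(f)=\|f-\int f\,d\nu\|_{L_2(\nu)}$. This seminorm is the distance from
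$f$ to the constants. For $x\in B_X$, the intermediate value theorem gives
$c\in[0,1]$ for which the two integrals in \eqref{n1} are equal. Then
$\int(|x|-c)^2d\nu\le32\beta$, and so
\begin{equation}\label{sd}
 \sd(|x|^2)\le12\sqrt\beta\qquad(x\in B_X).
\end{equation}
Since
$\Ree(x\overline{x_0})=|\frac{x+x_0}2|^2-|\frac{x-x_0}2|^2$, we get
$\sd(\Ree(x\overline{x_0}))\le24\sqrt\beta$. In the complex case, replacing
$x$ by $-ix$ gives the same bound for the imaginary part. Thus
$\sd(x\overline{x_0})^2\le1152\beta\le12\sqrt\beta$, and
\[
 0\le\int|x|^2d\nu-|\chi(x)|^2
 =\int|x|^2(1-|x_0|^2)\,d\nu+\sd(x\overline{x_0})^2\le40\sqrt\beta .
\]
With \eqref{sd}, this gives
$\int\bigl||x|^2-|\chi(x)|^2\bigr|\,d\nu\le52\sqrt\beta$. Using \eqref{n3} and
$\|x*y-P(|x|^2y)\|\le\beta^9$, we conclude that
\[
 \bigl|\chi(x*y)-|\chi(x)|^2\chi(y)\bigr|
 \le\beta^9+8\beta^2+52\sqrt\beta\le53\sqrt\beta .
\]
This completes the proof.\qed

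\section{Construction of the Stonean space}\label{s:K}

\begin{proposition}\label{rough}
If $\lambda(X)<1+\eps_0$, then $d(X,C(K))\le1+7\cdot10^{-7}$ for some Stonean
space $K$.
\end{proposition}

\begin{proof}
Embed $X$ isometrically in some $\ell_\infty(\Gamma)=C(\Omega)$, and choose a
projection $P$ onto $X$ with $\|P\|\le1+\eps_0$. Put $n=10^6$ and
$\alpha=1/(12n)$. Note that $\alpha>53\sqrt\beta$. The set
\[
 \Phi=\bigl\{\chi\in B_{X^*}:
 \bigl|\chi(x*y)-|\chi(x)|^2\chi(y)\bigr|\le\alpha
 \text{ for all }x,y\in B_X\bigr\}
\]
is weak$^*$ compact. Call $L\subseteq\Phi$ \emph{half-norming} if for each
unit vector $x$ there is $\chi\in L$ with $|\chi(x)|\ge1/2$. By
Proposition~\ref{char}, $\Phi$ is half-norming. By compactness and Zorn's
lemma, there is a minimal closed half-norming set $L\subseteq\Phi$.

\smallskip
\emph{Step 1: $L$ is almost norming.}
Let $\|x\|=1$. Put $y_0=x$ and $y_{j+1}=x*y_j$. By induction,
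\[
 \bigl|\chi(y_n)-|\chi(x)|^{2n}\chi(x)\bigr|\le n\alpha=\tfrac1{12}
 \qquad(\chi\in\Phi).
\]
Proposition~\ref{char}, applied with $x_0=x$, now gives
$\|y_n\|\ge1-(2n+1)\alpha-\frac1{12}\ge\frac23$. So some $\chi\in L$ has
$|\chi(y_n)|\ge\frac13$. For this $\chi$ we get $|\chi(x)|^{2n+1}\ge\frac14$,
and hence $|\chi(x)|\ge2^{-1/n}$.

Let $\rho\colon K\to L$ be as in (F3), and define $T\colon X\to C(K)$ by
$Tx(k)=\rho(k)(x)$. Then
\[
 2^{-1/n}\|x\|\le\|Tx\|\le\|x\|.
\]
Since $2^{1/n}<1+7\cdot10^{-7}$, it remains to show that $T$ is onto.

\smallskip
\emph{Step 2: peaking.}
For every non-empty open $W\subseteq K$ there are $g\in TX$ and $k\in W$ with
\begin{equation}\label{peak}
 g(k)=\|g\|=1,\qquad|g|\le\tfrac23\ \text{ on }K\setminus W .
\end{equation}
Indeed, $\rho(K\setminus W)$ is a proper closed subset of $L$, so it is not
half-norming. Hence some unit vector $x$ has $|Tx|<1/2$ off $W$. As
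$\|Tx\|\ge3/4$, a scalar multiple of $Tx$ satisfies \eqref{peak}.

\smallskip
\emph{Step 3: surjectivity.}
By (F1), there is a projection $R$ of $C(K)$ onto $TX$ with $\|R\|\le1.01$.
Suppose that $\ker R\ne\{0\}$. Choose $f\in\ker R$ of norm one that takes the
value $1$. Let $g$ satisfy \eqref{peak} for $W=\{|f-1|<0.1\}$. Then let
$g',k'$ satisfy \eqref{peak} for the non-empty open set
$W'=W\cap\{|g-1|<0.1\}$.

Put $m=R^*\delta_{k'}$. From
$1=\int g'\,dm\le\|m\|-\frac13|m|(K\setminus W')$ we get
$|m|(K\setminus W')\le0.03$. Since $R(g-f)=g$ and $|g-f|\le0.2$ on $W'$,
\[
 0.9\le|g(k')|=\Bigl|\int(g-f)\,dm\Bigr|\le0.2\cdot1.01+2\cdot0.03<0.3 .
\]
This contradiction shows that $TX=C(K)$.
\end{proof}

\section{Cancellation of first-order errors}\label{s:sharp}

\begin{proposition}\label{boot}
Let $K$ be Stonean and $0<\eta\le10^{-3}$. Suppose that
$A\colon C(K)\to\ell_\infty(\Gamma)$ and
$B\colon\ell_\infty(\Gamma)\to C(K)$ satisfy
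\[
 BA=I,\qquad\|A\|\le1,\qquad\|B\|\le1+\eta .
\]
Then there are linear contractions $J\colon C(K)\to\ell_\infty(\Gamma)$ and
$S\colon\ell_\infty(\Gamma)\to C(K)$ with
\[
 \|BJ-I\|\le5\eta,\qquad\|SABJ-I\|\le11\eta^{4/3}.
\]
\end{proposition}

\begin{proof}
Write $\ell_\infty(\Gamma)=C(\Omega)$ and $r=\eta^{2/3}\le0.01$. With
$\widehat A,\widehat B$ from Lemma~\ref{majorant}, define positive measures
\[
 a_s=\widehat A^*\delta_s\quad(s\in\Omega),\qquad
 b_k=\widehat B^*\delta_k,\quad
 \ell_k=(\widehat B\widehat A)^*\delta_k\quad(k\in K).
\]
Thus $\|a_s\|\le1$ and $\|b_k\|\le1+\eta$. Throughout the proof, $f$ denotes an
element of $B_{C(K)}$.

\smallskip
\emph{Step 1: a partition.}
There are disjoint non-empty clopen sets $U_i\subseteq K$, with dense union,
such that
\begin{equation}\label{diag}
 \ell_k(U_i\setminus\{k\})\le\eta^2\qquad(k\in U_i).
\end{equation}
By Zorn's lemma it suffices to find one such set inside a given non-empty open
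set $W$. Let $t=\inf_{k\in W}\ell_k(\{k\})$. By regularity, there are a point
$k_0$ and a clopen set $U'$ with $k_0\in U'\subseteq W$ and
$\ell_{k_0}(U')<t+\eta^2$. The function $k\mapsto\ell_k(U')$ is continuous, so
this inequality persists on a clopen neighbourhood $U\subseteq U'$ of $k_0$.
For $k\in U$ we then have
$\ell_k(U\setminus\{k\})\le\ell_k(U')-t<\eta^2$.

\smallskip
\emph{Step 2: the operator $J$.}
Put $v_i=A1_{U_i}$ and $u_i=1-|v_i|$. Since $|v_i|+|v_j|\le1$ for $i\ne j$,
the sets $\Gamma_i=\{\gamma\in\Gamma:u_i(\gamma)<r\}$ are disjoint. Let
$\Omega_i$ be the closure of $\Gamma_i$ in $\Omega$. It is clopen, and its
complement is the closure of $\Gamma\setminus\Gamma_i$. So $u_i\le r$ on
$\Omega_i$ and $u_i\ge r$ off $\Omega_i$.

Let $\theta_i=v_i/|v_i|$ on $\Omega_i$ and $\theta_i=0$ elsewhere. For
$s\in\Omega_i$ we have $a_s(U_i)\ge|v_i(s)|\ge1-r$. Define
\begin{equation}\label{J}
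 Jf(s)=\frac{\theta_i(s)}{a_s(U_i)}\int_{U_i}f\,da_s\qquad(s\in\Gamma_i),
\end{equation}
and $Jf=Af$ on $\Gamma\setminus\bigcup_i\Gamma_i$. Then $\|J\|\le1$. By
continuity, \eqref{J} holds for all $s\in\Omega_i$.

Put $E=J-A$. For $s\in\Gamma_i$ write $A^*\delta_s=\omega a_s$ with
$|\omega|\le1$. Then
\[
 \int_{U_i}|\theta_i(s)-\omega|^2da_s\le2a_s(U_i)-2|v_i(s)|\le2r .
\]
Consequently,
\[
 |Ef(s)|\le(1-a_s(U_i))+\int_{U_i}|\theta_i(s)-\omega|\,da_s+a_s(K\setminus U_i)
 \le2r+\sqrt{2r}\le2\eta^{1/3}.
\]
At a point of $\Gamma\setminus\Gamma_i$, either $Ef$ vanishes, or the point
lies in another $\Gamma_j$ and $u_i\ge1-r$ there. By continuity,
\begin{equation}\label{off}
 |Ef|\le3\eta^{1/3}u_i\quad\text{on }\Omega\setminus\Omega_i .
\end{equation}

\smallskip
\emph{Step 3: the operator $S$.}
Fix $i$ and $k\in U_i$. Write $B^*\delta_k=\sigma b_k$ with $|\sigma|\le1$.
Since $BA=I$, we have $\int\sigma v_i\,db_k=1$. Hence $\|b_k\|\ge1$ and
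\[
 \int(1-\Ree(\sigma v_i))\,db_k\le\eta .
\]
The integrand is at least $u_i\ge0$. On $\Omega_i$ it is also at least
$|v_i|(1-\Ree(\sigma\theta_i))\ge\frac14|\sigma-\overline{\theta_i}|^2$.
Therefore
\begin{equation}\label{moments}
 \int u_i\,db_k\le\eta,\qquad
 \int_{\Omega_i}u_i^2\,db_k\le r\eta,\qquad
 \int_{\Omega_i}|\sigma-\overline{\theta_i}|^2db_k\le4\eta .
\end{equation}
In particular $b_k(\Omega\setminus\Omega_i)\le\eta/r=\eta^{1/3}$, and so
\begin{equation}\label{mass}
 |b_k(\Omega_i)-1|\le\eta^{1/3}\le0.1 .
\end{equation}
For $g\in C(\Omega)$ define
\[
 Sg(k)=\frac1{b_k(\Omega_i)}\int_{\Omega_i}\overline{\theta_i}\,g\,db_k
 \qquad(k\in U_i).
\]
This function is continuous on $\bigcup_iU_i$ and bounded by $\|g\|$. By (F2)
we obtain a linear contraction $S\colon C(\Omega)\to C(K)$.

\smallskip
\emph{Step 4: estimates.}
Keep $i$, $k\in U_i$ and $\sigma$ as in Step 3, and put
$w(s)=a_s(U_i\setminus\{k\})$. This is the supremum of the increasing net of
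continuous functions $\widehat A1_O$, where $O$ runs over the clopen subsets
of $U_i\setminus\{k\}$. Since $b_k$ is Radon, \eqref{diag} gives
\[
 \int w\,db_k=\sup_O\ell_k(O)\le\eta^2.
\]
On $\Omega_i$, formula \eqref{J} and the bound
$a_s(K\setminus U_i)\le u_i(s)$ give
\[
 |Jf-\theta_if(k)|\le3w,\qquad|Af-v_if(k)|\le2w+u_i .
\]
As $|\theta_i-v_i|=u_i$ there,
\begin{equation}\label{on}
 |Ef|\le2u_i+5w\quad\text{on }\Omega_i .
\end{equation}
Integrating these bounds and using \eqref{moments} and \eqref{mass}, we get
\[
 |SJf(k)-f(k)|\le4\eta^2,\qquad|SEf(k)|\le3\eta .
\]
Next,
\[
 (B-S)Ef(k)=\int_{\Omega\setminus\Omega_i}\sigma\,Ef\,db_k
 +\int_{\Omega_i}(\sigma-\overline{\theta_i})\,Ef\,db_k
 +(b_k(\Omega_i)-1)\,SEf(k).
\]
The first term has modulus at most $3\eta^{4/3}$, by \eqref{off} and
\eqref{moments}. By \eqref{on}, \eqref{moments} and Cauchy--Schwarz, the
second has modulus at most
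$2\sqrt{4\eta}\sqrt{r\eta}+10\eta^2=4\eta^{4/3}+10\eta^2$. The third has
modulus at most $3\eta^{4/3}$, by \eqref{mass}.

Since $\bigcup_iU_i$ is dense, we have proved
\[
 \|SJ-I\|\le4\eta^2,\qquad\|SE\|\le3\eta,\qquad
 \|(B-S)E\|\le10\eta^{4/3}+10\eta^2 .
\]
It follows that $\|BJ-I\|=\|BE\|\le5\eta$ and $\|SA-I\|\le4\eta$. Finally,
$BA=I$ and $J=A+E$ give the identity
\[
 SABJ-I=(SJ-I)+(B-S)E+(SA-I)BE .
\]
The right side has norm at most $10\eta^{4/3}+34\eta^2\le11\eta^{4/3}$.
\end{proof}

\section{Proof of Theorem~\ref{A}}

For uniqueness and for the isometric assertion we need a known stability
property of the Banach--Stone theorem (compare \cite{Jar}). We include a short
proof for Stonean spaces.

\begin{lemma}\label{BS}
Let $K,K'$ be Stonean. Let $T\colon C(K)\to C(K')$ be a surjective isomorphism
with $\|T\|\le1$ and $\|T^{-1}\|\le1+\tau$, where $0\le\tau\le1/10$. Then
$\|T-W\|\le8\tau$ for some surjective linear isometry $W$.
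\end{lemma}

\begin{proof}
Let $|f|\equiv1$ and $g=1-|Tf|$. Then $\|Tf+\theta g\|\le1$ for all unimodular
scalars $\theta$, so
\[
 1+\|T^{-1}g\|=\max_\theta\|f+\theta T^{-1}g\|\le1+\tau .
\]
Hence $\|g\|\le\tau$, that is, $|Tf|\ge1-\tau$. Multiplying $T$ by a
unimodular function, we may assume that $1-\tau\le T1\le1$.

Let $U\subseteq K$ be clopen, and let $a,b$ be the values of $T1_U$ and
$T1_{K\setminus U}$ at a point of $K'$. Then $1-\tau\le|a+\theta b|\le1$ for
all unimodular $\theta$, so $\min\{|a|,|b|\}\le\tau/2$. Thus $T1_U$ is within
$2\tau$ of a unique continuous $\{0,1\}$-valued function, which we call $W1_U$.

Since $6\tau<1$, this assignment is finitely additive in $U$. Also $W1=1$, and
$W1_U\ne0$ when $U\ne\emptyset$. So $W$ extends to a linear isometry of $C(K)$
into $C(K')$. Every measure $m$ on $K$ satisfies $\|m\|\le4\sup_U|m(U)|$,
whence $\|T-W\|\le8\tau$. As $8\tau(1+\tau)<1$, the operator $W$ is onto.
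\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Take $K$ from Proposition~\ref{rough}. Write $\lambda=\lambda(X)$,
$d=d(X,C(K))$ and $\eta=\lambda d-1$. Then $0\le\eta<10^{-6}$, and
$\lambda\le d$ by (F1).

Embed $X$ isometrically in some $\ell_\infty(\Gamma)$. Let $\lambda'>\lambda$
and $d'>d$ satisfy $\eta':=\lambda'd'-1\le10^{-3}$. Choose a projection $P$
onto $X$ with $\|P\|\le\lambda'$, and a surjective isomorphism
$A\colon C(K)\to X$ with $\|A\|\le1$ and $\|A^{-1}\|\le d'$. Apply
Proposition~\ref{boot} to $A$, $B=A^{-1}P$ and $\eta'$.

The operator $BJ$ is invertible, so $T=ABJ=PJ$ maps $C(K)$ isomorphically onto
$X$. Moreover,
\[
 (1-11\eta'^{\,4/3})\|f\|\le\|STf\|\le\|Tf\|\le\lambda'\|f\| .
\]
Letting $\lambda'\downarrow\lambda$ and $d'\downarrow d$ gives
$d(1-11\eta^{4/3})\le\lambda$. Hence
\[
 d-\lambda\le\lambda(d-\lambda)\le11(1+\eta)\eta^{4/3}\le12\eta^{4/3}
 \le0.12\,\eta .
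\]
It follows that
$\eta=\lambda(d-\lambda)+\lambda^2-1\le0.12\,\eta+2.1(\lambda-1)$, and so
$\eta\le2.4(\lambda-1)$. Therefore
\[
 d-\lambda\le12\cdot2.4^{4/3}(\lambda-1)^{4/3}\le40(\lambda-1)^{4/3},
\]
which proves \eqref{main}.

If a Stonean space $K'$ also satisfies \eqref{main}, then
$d(C(K),C(K'))<1.1$. By Lemma~\ref{BS} and the Banach--Stone theorem, $K'$ is
homeomorphic to $K$.

Suppose finally that $\lambda=1$, so that $d=1$. For $j\ge1$ put
$\tau_j=100^{-j}$, and choose surjective isomorphisms $T_j\colon C(K)\to X$
with $\|T_j\|\le1$ and $\|T_j^{-1}\|\le1+\tau_j$. Lemma~\ref{BS} applies to
$(1+\tau_j)^{-1}T_{j+1}^{-1}T_j$ with $\tau=3\tau_j$. It gives a surjective
isometry $W$ of $C(K)$ with $\|T_j-T_{j+1}W\|\le25\tau_j$. Replace $T_{j+1}$
by $T_{j+1}W$, successively for $j=1,2,\dots$. The resulting sequence converges
in norm to an isometry. This isometry is onto, because the inverses $T_j^{-1}$
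are uniformly bounded.
\end{proof}

\section{Proof of Theorem~\ref{B}}

Apply Theorem~\ref{A} to $Y^*$, and let $d(Y^*,C(K))-1<\tau<1/4$. Choose a
surjective isomorphism $T\colon C(K)\to Y^*$ with $\|T\|\le1$ and
$\|T^{-1}\|\le1+\tau$. For $y\in Y$ define a measure $m_y$ on $K$ by
$\int f\,dm_y=(Tf)(y)$. Then
\[
 (1+\tau)^{-1}\|y\|\le\|m_y\|\le\|y\|.
\]

Let $F\subseteq K$ be closed and nowhere dense, and let $f\in B_{C(K)}$. As $U$
decreases through the clopen supersets of $F$, the bounded net $T(f1_U)$ has a
weak$^*$ cluster point, which we write as $Tg$. By regularity,
\[
 \int g\,dm_y=\int_Ff\,dm_y\qquad(y\in Y).
\]
Let $O$ be a clopen set disjoint from $F$, and let $\theta$ be a unimodular
scalar. Eventually $\|f1_U+\theta1_O\|\le1$. Hence $\|T(g+\theta1_O)\|\le1$,
and so $\|g+\theta1_O\|\le1+\tau$. It follows that $|g|\le\tau$ on the dense
set $K\setminus F$, and thus $\|g\|\le\tau$. Taking the supremum over $f$, we
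obtain
\[
 |m_y|(F)\le\tau\|m_y\| .
\]

Let $\Pi$ be the band projection of $C(K)^*$ onto $N(K)$. For any measure $m$
we have $\|m-\Pi m\|=\sup_F|m|(F)$, where $F$ runs over the closed nowhere
dense sets. Indeed, $m-\Pi m$ is the restriction of $m$ to the union of an
increasing sequence of such sets whose $|m|$-measures tend to the supremum.
Thus $\|m_y-\Pi m_y\|\le\tau\|m_y\|$, and
\[
 \frac{1-\tau}{1+\tau}\|y\|\le\|\Pi m_y\|\le\|y\| .
\]
In particular, $M=\{\Pi m_y:y\in Y\}$ is a closed subspace of $N(K)$.

If $\|f\|=1$, then $\|Tf\|>1/2$, so some $y\in B_Y$ has
$|\int f\,dm_y|>1/2$. For this $y$ we have $\int f\,d\Pi m_y\ne0$. So $M$
separates the elements of $C(K)$. By (F4), $N(K)^*=C(K)$, and the Hahn--Banach
theorem gives $M=N(K)$. Therefore
\[
 d(Y,N(K))\le\frac{1+\tau}{1-\tau}.
\]
Now let $\tau$ decrease to $d(Y^*,C(K))-1$, which is at most
$1.1(\lambda(Y^*)-1)$ by \eqref{main}. Since $N(K)$ is an $L_1$-space, this
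proves the stated estimate.

It remains to check the two special cases. Let $Y$ be an
$\mathcal L_{1,\lambda}$-space. Then $Y$ is the directed union of
finite-dimensional subspaces $E$ with $d(E,\ell_1^{\dim E})\le\lambda$. Given
$Z\supseteq Y^*$, each restriction map $Y^*\to E^*$ extends to $Z$ with norm at
most $\lambda$. A pointwise limit of these extensions, along an ultrafilter
refining the order filter, is a projection of $Z$ onto $Y^*$. Hence
$\lambda(Y^*)\le\lambda$.

If instead $Y$ is the range of a projection $R$ on an $L_1$-space, then the
identity of $Y^*$ factors through the dual of that $L_1$-space by operators of
norms at most $\|R\|$ and $1$. This dual is $1$-injective, so
$\lambda(Y^*)\le\|R\|$.\qed

\end{document}
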